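\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\Gm}{\Gamma}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\T}{{\mathbf{T}}}
\newcommand{\Mon}{{\mathrm{Mon}}}
\newcommand{\SM}{\setminus}
\newcommand{\ov}{\overline}
\newcommand{\andeqn}{\qquad {\mbox{and}} \qquad}

\title[Topologically free minimal actions]{Crossed products by
topologically free minimal actions of amenable groups}
\author{Claude}
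\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countable amenable group $\Gm$ act minimally and topologically
freely on a compact metric space $X$.
We prove that $C^* (\Gm, X)$ has stable rank one whenever the action has
dynamical comparison. No Rokhlin property is needed.
We obtain stable rank one for all such $\Gm$ when $X$ is finite
dimensional, and for all $X$ when $\Gm$ has locally subexponential
growth. For the second case, we show that every action of such a group
on a compact metric space has dynamical comparison.
An example on the Cantor set shows that real rank zero, comparison of
projections by traces, and ${\mathcal{Z}}$-stability can all fail.
\end{abstract}

\maketitle

In Theorem~6.11 of~\cite{Ph}, Phillips established three properties of
the crossed product of the Cantor set by a free minimal action of
$\Z^d$: it has stable rank one, it has real rank zero, and traces
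determine the order on its projections.
He asked (Question~8.4 of~\cite{Ph}) whether these hold for minimal
actions of an arbitrary countable amenable group which are only
\emph{topologically free}, meaning that the points with trivial isotropy
are dense. (The term in~\cite{Ph} is ``essentially free''.)
For the first and third properties, he also asked about finite
dimensional spaces (Question~8.5 of~\cite{Ph}).

In this paper we answer both questions.
Let a countable amenable group $\Gm$ act minimally and topologically
freely on a compact metric space $X$.
We prove that $C^* (\Gm, X)$ has stable rank one, and hence cancellation
of projections, in each of the following cases:
\begin{itemize}
\item
$X$ has finite covering dimension, with no further condition on $\Gm$
(Theorem~\ref{MainFD}).
\item
The finitely generated subgroups of $\Gm$ have subexponential growth,
or more generally $\Gm$ is supramenable, with no further condition on
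$X$ (Theorem~\ref{MainSA}).
\item
The action has dynamical comparison (Theorem~\ref{tsr1}).
\end{itemize}
The other two properties do not survive. Both fail in
Example~\ref{Ex}, in which $X$ is the Cantor set.

We should describe what was already known.
For free actions on finite dimensional spaces, the recent comparison
theorem of Glasner and Liu~\cite{GL}, together with \cite{Kr}
and~\cite{KS}, gives almost finiteness for every infinite amenable
group. The crossed product of a free minimal action is then
${\mathcal{Z}}$-stable, and so has stable rank one~\cite{Rr2}.
(See also~\cite{Sz}.)
The theory of almost finiteness extends to actions which are free almost
everywhere for every invariant measure~\cite{GGGKN}.
However, Joseph~\cite{Js} found topologically free minimal Cantor
actions of amenable groups which lack this property, and are therefore
not almost finite. Among actions of that kind, ${\mathcal{Z}}$-stability
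has been proved for particular families (\cite{HW}, \cite{GGGKN}).
Example~\ref{Ex} shows that it is false in general, so that our first
case cannot be reached by this route.

On arbitrary compact metric spaces, stable rank one was proved for free
minimal actions of $\Z$ by Alboiu and Lutley~\cite{AL}, of $\Z^d$ by Li
and Niu~\cite{LN}, and of groups with finite conjugacy classes by
Naryshkin~\cite{Nr2}.
Our second case contains these results, and as far as we know it is new
even for free actions of the discrete Heisenberg group.
The general criteria, due to Li and Niu~\cite{LN} and to Bell, Geffen,
and Kerr~\cite{BGK}, apply to amenable group actions which have both a
comparison property and the uniform Rokhlin property.
Our third case removes the Rokhlin property from the version
in~\cite{BGK}.
To get the second case from the third, we prove that every action of a
supramenable group on a compact metric space has dynamical comparison
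(Theorem~\ref{CompSA}).
This was known on zero dimensional spaces
(\cite{DZ} for subexponential growth; \cite{GL}; see also~\cite{LMW}),
and for minimal actions of groups of polynomial growth~\cite{Nr1}.
We do not settle the case in which $\Gm$ is a general amenable group
and $X$ is infinite dimensional.

Like \cite{Ph}, \cite{LN}, and~\cite{BGK}, we follow the strategy of
R{\o}rdam~\cite{Rr1}, in which a zero divisor is multiplied by a unitary
to put it in triangular form.
The difference is in the source of the triangular form, since we have no
towers. We use a lemma of Petridis~\cite{Pt} from additive
combinatorics. It provides a F{\o}lner set such that every union of its
translates has small boundary, however much the translates overlap.
Such a statement is unaffected by isotropy.

The plan is as follows.
Section~\ref{Sec:Cmp} fixes terminology.
In Section~\ref{Sec:Ht} we build the functions which replace towers, and
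in Section~\ref{Sec:tsr} we use them to deduce stable rank one from a
weak form of comparison.
That hypothesis is verified for finite dimensional spaces in
Section~\ref{Sec:FD}, which is the only place we rely on~\cite{GL}, and
for supramenable groups in Section~\ref{Sec:SA}.
Section~\ref{Sec:Ex} gives the example and two questions.

\section{Invariant measures and comparison}\label{Sec:Cmp}

This section sets up notation and records a standard averaging lemma.

\begin{cnv}\label{Conv}
Throughout, $\Gm$ is a countable discrete amenable group acting on the
left on a nonempty compact metric space $X$, and $M$ is the set of
invariant Borel probability measures on $X$.
F{\o}lner sequences are left F{\o}lner sequences, and $|S|$ is the
cardinality of $S$.
For $S \subset \Gm$ and $Y \subset X$ we write
$S Y = \bigcup_{\gm \in S} \gm Y$.
We abbreviate $\{ x \in X \colon h (x) \leq t \}$ to $\{ h \leq t \}$,
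and so on.

The full and reduced crossed products agree, and are written
$C^* (\Gm, X)$. The canonical unitaries $u_{\gm}$ satisfy
$u_{\gm} f u_{\gm}^* = f \circ \gm^{-1}$ for $f \in C (X)$.
The finite sums $\sum_{\gm} f_{\gm} u_{\gm}$ form a dense *-subalgebra
$C_{\mathrm{c}} (\Gm, C (X))$.
\end{cnv}

The first two parts of the next definition are from~\cite{Kr}.

\begin{dfn}\label{CmpDfn}
(1)
For $K \subset X$ compact and $V \subset X$ open, we write $K \prec V$
if there are open sets $U_1, \dots, U_n$ covering $K$ and
$\gm_1, \dots, \gm_n \in \Gm$ such that $\gm_1 U_1, \dots, \gm_n U_n$
are pairwise disjoint subsets of $V$.

(2)
The action has \emph{dynamical comparison} if $K \prec V$ whenever $K$
is compact, $V$ is open, and $\mu (K) < \mu (V)$ for all $\mu \in M$.

(3)
The action has \emph{comparison for small sets} if for every nonempty
open set $V$ there is $\dt > 0$ such that $K \prec V$ whenever $K$ is
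compact and $\mu (K) < \dt$ for all $\mu \in M$.
\end{dfn}

\begin{rmk}\label{MinRmk}
Suppose the action is minimal.
Finitely many translates of any nonempty open set $V$ cover $X$, so
$\inf_{\mu \in M} \mu (V) > 0$.
Thus dynamical comparison implies comparison for small sets.
If moreover $X$ is infinite, then all orbits are infinite and $X$ has no
isolated points.
\end{rmk}

\begin{lem}\label{Average}
Let $K \subset X$ be compact, let $V \subset X$ be open, and suppose
$\mu (K) < \mu (V)$ for all $\mu \in M$.
Then there are a compact neighborhood $K'$ of $K$, an open set $V'$ with
$\ov{V'} \subset V$, and a nonempty finite set $F \subset \Gm$, such
that
\[
| \{ \gm \in F \colon \gm x \in K' \} |
  < | \{ \gm \in F \colon \gm x \in V' \} |
\]
for all $x \in X$.
\end{lem}

\begin{proof}
Take compact neighborhoods $K_n$ of $K$ decreasing to $K$, open sets
$V_n$ increasing to $V$ with $\ov{V_n} \subset V$, and a F{\o}lner
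sequence $(F_n)$.
If no triple $(K_n, V_n, F_n)$ works, there are $x_n \in X$ such that
the average $\mu_n$ of the point masses at $\gm x_n$, for $\gm \in F_n$,
satisfies $\mu_n (K_n) \geq \mu_n (V_n)$.
Then $\mu_n (K_l) \geq \mu_n (V_l)$ for $l \leq n$.
A weak* limit point $\mu$ of $(\mu_n)$ is in $M$.
Since $K_l$ is closed and $V_l$ is open, $\mu (K_l) \geq \mu (V_l)$ for
all $l$. So $\mu (K) \geq \mu (V)$, a contradiction.
\end{proof}

\section{Height functions}\label{Sec:Ht}

In this section we sweep out $X$ by the sublevel sets of a continuous
function, slowly, and in such a way that every sublevel set is nearly
invariant. No form of freeness is assumed.

The first paragraph of the following proof is Petridis's
argument~\cite{Pt}.

\begin{lem}\label{Petridis}
Let $E \subset \Gm$ be a finite set containing $1$, and let $\ep > 0$.
Then there is a nonempty finite set $T \subset \Gm$ such that
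\[
\mu (E T Y) \leq (1 + \ep) \mu (T Y)
\]
for all $\mu \in M$ and all Borel sets $Y \subset X$.
\end{lem}

\begin{proof}
Choose a nonempty finite set $S \subset \Gm$ with
$|E S| \leq (1 + \ep) |S|$.
Among its nonempty subsets, choose $T$ to minimize
$\kappa = |E T| / |T|$.
Then $\kappa \leq 1 + \ep$, and $|E T'| \geq \kappa |T'|$ for all
$T' \subset T$.
We claim that $|E T C| \leq \kappa |T C|$ for every finite set
$C \subset \Gm$. This is clear for $C = \varnothing$.
Assume it for $C$, let $C' = C \cup \{ \gm \}$, and set
$T' = \{ \eta \in T \colon \eta \gm \in T C \}$.
Then $|T C'| = |T C| + |T| - |T'|$ and $E T' \gm \subset E T C$. So
\[
|E T C'| \leq |E T C| + |E T| - |E T'|
  \leq \kappa \big( |T C| + |T| - |T'| \big) = \kappa |T C'|.
\]
The claim follows by induction.

Now let $F \subset \Gm$ be finite, and set $F' = T T^{-1} E^{-1} F$.
For $x \in X$, apply the claim to
$C = \{ \gm \in T^{-1} E^{-1} F \colon \gm x \in Y \}$ to get
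\[
| \{ \gm \in F \colon \gm x \in E T Y \} |
  \leq |E T C| \leq \kappa |T C|
  \leq \kappa \, | \{ \gm \in F' \colon \gm x \in T Y \} |.
\]
Integration gives $|F| \mu (E T Y) \leq \kappa |F'| \mu (T Y)$.
As $F$ runs through a F{\o}lner sequence, $|F'| / |F| \to 1$.
\end{proof}

The next proof staggers the levels of one function along its translates.
For related uses of varying thresholds, see \cite{Nr1} and~\cite{Nr2}.

\begin{lem}\label{Slab}
Suppose the action is minimal and $X$ is infinite, and let $\ep > 0$.
Then there is a continuous function $\ph \colon X \to [0, \infty)$ such
that $\mu ( \{ t \leq \ph < t + 1 \} ) < \ep$ for all $t \in \R$ and
$\mu \in M$.
\end{lem}

\begin{proof}
Since orbits are infinite, some nonempty open set $W$ has more than
$1 / \ep$ pairwise disjoint translates. So $\mu (W) < \ep$ for all
$\mu \in M$.
Choose a continuous function $\psi \colon X \to [0, 1]$ which is $1$ off
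$W$ and $0$ on a nonempty open set $W_0$.
Choose $\gm_1, \dots, \gm_N$ with
$X = \bigcup_{i = 1}^N \gm_i^{-1} W_0$, and define
\[
\ph (x) = \min_{1 \leq i \leq N} \big( i + N \psi (\gm_i x) \big).
\]
Then $\ph \leq N$, so the minimum can be attained at $i$ only if
$\gm_i x \in W$. Hence
\[
\{ t \leq \ph < t + 1 \} \subset \bigcup_{i = 1}^N \gm_i^{-1}
   \big( W \cap \{ t - i \leq N \psi < t - i + 1 \} \big).
\]
The $N$ sets in parentheses are pairwise disjoint subsets of $W$, so the
right side has measure at most $\mu (W)$.
\end{proof}

\begin{prp}\label{Height}
Suppose the action is minimal and $X$ is infinite.
Let $E \subset \Gm$ be a finite set containing $1$, and let $\dt > 0$.
Then there are continuous functions $h, k \colon X \to [0, \infty)$ such
that:
\begin{itemize}
\item[(1)]
$k (\gm x) \leq h (x)$ for all $\gm \in E$ and $x \in X$.
In particular, $k \leq h$.
\item[(2)]
$\mu ( \{ k \leq t + 3 \} \cap \{ h \geq t \} ) < \dt$ for all
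$t \in \R$ and $\mu \in M$.
\end{itemize}
\end{prp}

\begin{proof}
Take $T$ from Lemma~\ref{Petridis} with $\ep = \dt / 2$, and then $\ph$
from Lemma~\ref{Slab} with $\ep = \dt / (8 |T|)$. Define
\[
h (x) = \min_{\eta \in T} \ph (\eta^{-1} x) \andeqn
k (x) = \min_{\gm \in E} h (\gm^{-1} x).
\]
Part~(1) is immediate.
For~(2), set $Y = \{ \ph \leq t + 3 \}$.
Then $\{ h \leq t + 3 \} = T Y$ and $\{ k \leq t + 3 \} = E T Y$.
The set in~(2) is therefore contained in
\[
(E T Y \SM T Y) \cup T \{ t \leq \ph \leq t + 3 \}.
\]
The first of these sets has measure at most $\dt / 2$, and the second
has measure less than $4 |T| \cdot \dt / (8 |T|) = \dt / 2$.
\end{proof}

\section{Stable rank of the crossed product}\label{Sec:tsr}

We now show that comparison for small sets implies stable rank one, that
is, density of the invertible elements~\cite{Rf}.
The main step is the following proposition.
In its proof, an open set on which $a$ vanishes serves as temporary
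storage. We sweep downwards through the values of $h$. A vector located
at $x$ is put in storage at time about $h (x)$, and is kept there until
after time $k (x)$. Proposition~\ref{Height}(2) ensures that there is
always enough room.

\begin{prp}\label{Nilp}
Suppose the action is minimal and has comparison for small sets, and $X$
is infinite.
Let $a \in C_{\mathrm{c}} (\Gm, C (X))$, and suppose there is a nonempty
open set $O \subset X$ such that $f a = a f = 0$ for all
$f \in C_0 (O)$.
Then there is a unitary $v \in C^* (\Gm, X)$ such that $v a$ is
nilpotent. In particular, $a$ is a limit of invertible elements.
\end{prp}

\begin{proof}
Represent $C^* (\Gm, X)$ faithfully and unitally on a Hilbert space $H$.
For a Borel set $Z \subset X$, let $H (Z)$ be the corresponding spectral
subspace for $C (X)$. Then $u_{\gm} H (Z) = H (\gm Z)$.
Set $Y = X \SM O$. By hypothesis, $a H (O) = 0$ and $a H \subset H (Y)$.

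Choose disjoint nonempty open sets $V_0$ and $V_1$ whose closures are
contained in $O$, and set $V = V_0 \cup V_1$.
Choose $\dt > 0$ which works in Definition~\ref{CmpDfn}(3) for both
$V_0$ and $V_1$.
Write $a = \sum_{\gm \in E} f_{\gm} u_{\gm}$ with $E$ finite and
$1 \in E$, and take $h$ and $k$ from Proposition~\ref{Height}.
Fix an integer $n \geq \max h$. For $s \in \Z$ set
\[
N_s = H ( V \cup \{ h \leq s \} ).
\]
Then $N_n = H$ and $a N_{-1} = 0$, and Proposition~\ref{Height}(1) gives
$a N_s \subset H ( Y \cap \{ k \leq s \} )$.
It suffices to find a unitary $v \in C^* (\Gm, X)$ such that
\begin{equation}\label{Goal}
v H ( Y \cap \{ k \leq s \} ) \subset N_{s - 1}
\qquad {\mbox{for $0 \leq s \leq n$.}}
\end{equation}
Indeed, then $(v a)^{n + 2} = 0$, and $a + \ld v^* = v^* (v a + \ld)$ is
invertible for all $\ld \neq 0$.

For $j \in \Z$ define a compact set by
\[
Q_j = Y \cap \{ k \leq j + 2 \} \cap \{ h \geq j - 1 \},
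\]
and let $V_j$ be $V_0$ or $V_1$ according to the parity of $j$.
Proposition~\ref{Height}(2) gives $Q_j \prec V_j$.
Take open sets $U_i$ and group elements $\gm_i$ which implement this
relation. Since $Q_j \cap \ov{V} = \varnothing$, we may assume that the
$U_i$ are disjoint from $V$.
Choose continuous functions $g_i \geq 0$, supported in $U_i$, with
$\sum_i g_i^2 = 1$ on $Q_j$. Set $c_j = \sum_i u_{\gm_i} g_i$.
The sets $\gm_i U_i$ are disjoint, so $c_j^* c_j = \sum_i g_i^2$. Thus
\begin{equation}\label{Cj}
c_j H \subset H (V_j), \qquad c_j H (V) = 0, \qquad
c_j^* c_j \xi = \xi \,\,\, {\mbox{for $\xi \in H (Q_j)$.}}
\end{equation}
In particular, $c_j^* H (Y) = 0$ and $c_{j - 1}^* c_j = 0$.
Let $\theta_j = \frac{\pi}{2} \max (0, \, 1 - |h - j|) \in C (X)$, and
define unitaries in $C^* (\Gm, X)$ by
\[
v_j = \exp ( c_j \theta_j - \theta_j c_j^* ) \andeqn
w_j = \exp \big( \tfrac{\pi}{2}
         ( c_{j - 1} c_j^* - c_j c_{j - 1}^* ) \big).
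\]
They have the following properties.
\begin{itemize}
\item[(a)]
If $j + 1 \leq s$, then $v_j$ and $w_j$ map $N_s$ into itself.
\item[(b)]
If $\xi \in H (Y)$, then $w_j \xi = \xi$.
If also $\theta_j \xi = 0$, then $v_j \xi = \xi$.
\item[(c)]
If $\xi \in H (Q_j)$ and $f \in C (X)$ is real, then
\[
v_j \big( \cos (f) \xi + c_j \sin (f) \xi \big)
  = \cos (f + \theta_j) \xi + c_j \sin (f + \theta_j) \xi.
\]
\item[(d)]
If $\xi \in H (Q_j \cap Q_{j - 1})$, then $w_j c_j \xi = c_{j - 1} \xi$.
\end{itemize}
In~(a) the exponents have range in $N_s$, and in~(b) they annihilate
$\xi$.
For~(c), it follows from~(\ref{Cj}) that, for every
$\zeta \in H (Q_j)$, the operator $c_j \theta_j - \theta_j c_j^*$ sends
$\zeta$ to $c_j \theta_j \zeta$ and $c_j \zeta$ to $- \theta_j \zeta$.
So the path
$\xi (t) = \cos (f + t \theta_j) \xi + c_j \sin (f + t \theta_j) \xi$
satisfies $\xi' (t) = ( c_j \theta_j - \theta_j c_j^* ) \xi (t)$, whence
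$\xi (1) = v_j \xi (0)$.
For~(d), the operator $c_{j - 1} c_j^* - c_j c_{j - 1}^*$ sends
$c_j \xi$ to $c_{j - 1} \xi$ and $c_{j - 1} \xi$ to $- c_j \xi$.

Define
\[
v = (w_{-1} v_{-1}) (w_0 v_0) \cdots (w_{n + 1} v_{n + 1}).
\]
To prove~(\ref{Goal}), by linearity we need only consider
\[
\xi \in H \big( Y \cap \{ k \leq s \} \cap \{ l \leq h < l + 1 \} \big)
\]
for integers $s, l \in \{ 0, \dots, n \}$.
On this set $\theta_l + \theta_{l + 1} = \frac{\pi}{2}$, and all other
$\theta_j$ vanish.
Set $r = \min (s, \, l + 1) - 2$, so that $-2 \leq r \leq l - 1$.
Since $k \leq h$, we have $k \leq r + 2$ on this set.
So $f \xi \in H (Q_j)$ for $r \leq j \leq l + 1$ and all $f \in C (X)$.

We apply the factors of $v$ to $\xi$ in turn.
By~(b), those with $j > l + 1$ fix $\xi$. By (b), (c), and~(d),
\[
w_{l + 1} v_{l + 1} \xi
   = \cos (\theta_{l + 1}) \xi + c_l \sin (\theta_{l + 1}) \xi.
\]
By~(c), $v_l$ sends this vector to $c_l \xi$, and by~(d), $w_l$ sends
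that to $c_{l - 1} \xi$.
For $r + 1 \leq j \leq l - 1$ we have $\theta_j \xi = 0$, so~(c) with
$f = \frac{\pi}{2}$ and~(d) give $w_j v_j c_j \xi = c_{j - 1} \xi$.
Thus the factors with $j > r$ take $\xi$ to
$c_r \xi \in H (V) \subset N_{s - 1}$.
The remaining factors have $j \leq r \leq s - 2$, so they preserve
$N_{s - 1}$ by~(a). This proves~(\ref{Goal}).
\end{proof}

Reductions of the following kind are also used in \cite{LN}
and~\cite{BGK}. We include a short proof.

\begin{lem}\label{ZeroDiv}
Suppose the action is minimal and topologically free.
Let $a \in C^* (\Gm, X)$ be noninvertible, and let $\ep > 0$.
Then there are unitaries $w_1, w_2 \in C^* (\Gm, X)$, an element
$b \in C_{\mathrm{c}} (\Gm, C (X))$, and a nonempty open set
$O \subset X$, such that $\| w_1 a w_2 - b \| < 3 \ep$ and
$f b = b f = 0$ for all $f \in C_0 (O)$.
\end{lem}

\begin{proof}
The algebra $C^* (\Gm, X)$ is simple~\cite{AS}.
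Any $\mu \in M$ induces a tracial state, necessarily faithful, so one
sided invertible elements are invertible.
Hence neither $a^* a$ nor $a a^*$ is invertible.

Choose $x \in X$ with trivial isotropy.
Let $(e_{\gm})_{\gm \in \Gm}$ be the standard basis of $l^2 (\Gm)$, and
define a representation by $\pi (f) e_{\gm} = f (\gm x) e_{\gm}$ and
$\pi (u_{\eta}) e_{\gm} = e_{\eta \gm}$.
The points $\gm x$ are distinct, so an operator commuting with
$\pi (C (X))$ is diagonal. It follows that $\pi$ is irreducible.
It is faithful by simplicity, so there are unit vectors $\xi_1$ and
$\xi_2$ with $\| \pi (a^*) \xi_1 \| < \ep$ and
$\| \pi (a) \xi_2 \| < \ep$.
The Kadison Transitivity Theorem provides unitaries
$w_1, w_2 \in C^* (\Gm, X)$ with $\pi (w_1^*) e_1 = \xi_1$ and
$\pi (w_2) e_1 = \xi_2$.
Approximating $w_1 a w_2$, we find $c \in C_{\mathrm{c}} (\Gm, C (X))$
with
\[
\| w_1 a w_2 - c \| < \ep, \qquad \| \pi (c) e_1 \| < \ep, \qquad
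\| \pi (c^*) e_1 \| < \ep.
\]

Write $c^* c$ as a finite sum $\sum_{\gm} f_{\gm} u_{\gm}$.
Then $f_1 (x) = \| \pi (c) e_1 \|^2 < \ep^2$.
Let $g \colon X \to [0, 1]$ be continuous and equal to $1$ on an open
neighborhood $O$ of $x$.
If its support is small enough, then $|f_1| < \ep^2$ there, and
$g u_{\gm} g = 0$ for each $\gm \neq 1$ occurring in the sum.
So $\| c g \|^2 = \| g^2 f_1 \| < \ep^2$.
Using $c c^*$ in the same way, we may also arrange that
$\| g c \| < \ep$.
Then $b = (1 - g) c (1 - g)$ satisfies $\| b - c \| < 2 \ep$, and has
the required properties.
\end{proof}

\begin{thm}\label{tsr1}
Let a countable amenable group $\Gm$ act minimally and topologically
freely on a compact metric space $X$.
Suppose the action has dynamical comparison, or merely comparison for
small sets.
Then $C^* (\Gm, X)$ has stable rank one and cancellation of projections.
\end{thm}

\begin{proof}
If $X$ is finite, then so is $\Gm$, and the algebra is finite
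dimensional. Otherwise, let $a$ be noninvertible and let $\ep > 0$.
By Remark~\ref{MinRmk} and Proposition~\ref{Nilp}, the element $b$ of
Lemma~\ref{ZeroDiv} is a limit of invertible elements.
So is $w_1^* b w_2^*$, which is within $3 \ep$ of $a$.
This proves stable rank one, and cancellation follows by
Proposition~6.5.1 of~\cite{Bl}.
\end{proof}

\section{Finite dimensional spaces}\label{Sec:FD}

Here we verify comparison for small sets when $X$ is finite dimensional.
The starting point is the following result, in which neither minimality
nor freeness is assumed.

\begin{thm}\label{GLThm}
(Glasner and Liu; part~(i) of the first main theorem of~\cite{GL}.)
Let a countably infinite amenable group $\Gm$ act on a nonempty zero
dimensional compact Hausdorff space $\Omega$.
Let $U, W \subset \Omega$ be compact open sets with $\nu (U) < \nu (W)$
for every invariant regular Borel probability measure $\nu$.
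Then there are a finite partition of $U$ into compact open sets $B_i$,
and elements $\gm_i \in \Gm$, such that the sets $\gm_i B_i$ are
pairwise disjoint subsets of $W$.
\end{thm}

For free actions, Kerr and Szab\'{o} pass from dimension zero to finite
dimension by means of the topological small boundary property
(Section~7 of~\cite{KS}). We use induction on dimension instead.
We need two facts about subsets of $X$, the sum theorem and the second
separation theorem (Section~1.5 of~\cite{En}).
As usual, $\dim (\varnothing) = -1$.
\begin{itemize}
\item[(D1)]
Every subset of a countable union of compact sets of dimension at most
$n$ has dimension at most $n$.
\item[(D2)]
Suppose $n \geq 0$ and $\dim (Z) \leq n$.
If $C$ is closed, $O$ is open, and $C \subset O$, then there is an open
set $U$ with $C \subset U \subset O$ and
$\dim (Z \cap \partial U) \leq n - 1$.
\end{itemize}

\begin{prp}\label{DimInd}
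Suppose $\Gm$ is infinite.
Let $K \subset X$ be compact with $\dim (K) \leq n$, and let
$V_0, \dots, V_n$ be disjoint open sets such that $\mu (K) < \mu (V_j)$
for all $j$ and all $\mu \in M$.
Then $K \prec V_0 \cup \cdots \cup V_n$.
\end{prp}

\begin{proof}
The case $n = -1$ is trivial. Let $n \geq 0$, and assume the result for
$n - 1$.
Apply Lemma~\ref{Average} to $K$ and $V_n$, obtaining $K'$, $V'$,
and $F$. By~(D1), the set $Z = \Gm K$ has dimension at most $n$.
By~(D2), there are open sets $U$ and $W$ with $K \subset U \subset K'$
and $V' \subset W \subset V_n$, such that $Z \cap \partial U$ and
$Z \cap \partial W$ have dimension at most $n - 1$.
For all $x \in X$ we have
\begin{equation}\label{Count}
\sum_{\gm \in F} \chi_U (\gm x) < \sum_{\gm \in F} \chi_W (\gm x).
\end{equation}

Let ${\mathcal{B}}$ be the Boolean algebra of subsets of $X$ generated
by the translates of $U$ and $W$, and let $\Omega$ be its Stone space.
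Then $\Gm$ acts on $\Omega$.
The canonical map $X \to \Omega$, which need not be continuous, is
equivariant and has dense range, and taking inverse images identifies
the compact open subsets of $\Omega$ with the members of
${\mathcal{B}}$.
By density, (\ref{Count}) holds on $\Omega$.
Integrating, we get $\nu (U) < \nu (W)$ for every invariant probability
measure $\nu$ on $\Omega$.
So Theorem~\ref{GLThm} gives a finite partition of $U$ into sets
$B_i \in {\mathcal{B}}$, and elements $\gm_i$, such that the
$\gm_i B_i$ are disjoint subsets of $W$.

We return to $X$.
There is a finite set $S \subset \Gm$ such that each $B_i$ is a Boolean
combination of the sets $\gm U$ and $\gm W$ with $\gm \in S$.
Then $\partial B_i \subset S (\partial U \cup \partial W)$.
So the compact set $L = K \SM \bigcup_i {\mathrm{int}} (B_i)$ is
contained in
\[
\bigcup_{\gm \in S} \gm \big( (\gm^{-1} K \cap \partial U)
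    \cup (\gm^{-1} K \cap \partial W) \big).
\]
By~(D1), $\dim (L) \leq n - 1$.
Hence $L \prec V_0 \cup \cdots \cup V_{n - 1}$.
The open sets implementing this relation, together with the sets
${\mathrm{int}} (B_i)$, show that $K \prec V_0 \cup \cdots \cup V_n$.
\end{proof}

\begin{thm}\label{MainFD}
Let a countable amenable group $\Gm$ act minimally and topologically
freely on a compact metric space $X$ of finite covering dimension.
Then $C^* (\Gm, X)$ has stable rank one and cancellation of projections.
\end{thm}

\begin{proof}
We may assume that $X$, and hence $\Gm$, is infinite.
Let $n = \dim (X)$.
By Remark~\ref{MinRmk}, any nonempty open set $V$ contains disjoint
nonempty open sets $V_0, \dots, V_n$, and
$\dt = \min_j \inf_{\mu \in M} \mu (V_j)$ is strictly positive.
Proposition~\ref{DimInd} shows that $\dt$ satisfies
Definition~\ref{CmpDfn}(3). Now apply Theorem~\ref{tsr1}.
\end{proof}

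\section{Groups of subexponential growth}\label{Sec:SA}

In this section the space is arbitrary and the restriction is on the
group. We use Rosenblatt's notion of supramenability~\cite{Rs} in its
F{\o}lner form. Its relevance to comparison in dimension zero was shown
by Liu, Ma, and Wu~\cite{LMW}.

\begin{dfn}\label{SADfn}
The group $\Gm$ is \emph{supramenable} if for every nonempty set
$Z \subset \Gm$, every finite set $D \subset \Gm$, and every $\ep > 0$,
there is a nonempty finite set $S \subset Z$ with
$|D S \cap Z| \leq (1 + \ep) |S|$.
\end{dfn}

This holds if $\Gm$ has locally subexponential growth, that is, if all
its finitely generated subgroups have subexponential growth.
Indeed, suppose it fails for $Z$, $D$, and $\ep$, and fix $\gm \in Z$.
By induction $|D^j \gm \cap Z| \geq (1 + \ep)^j$ for all $j$, so $D$
generates a group of exponential growth.

The relation $K \prec V$ asks for a matching which depends continuously
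on the point of $X$. We obtain it from an auction. Each point $x$ bids
for nearby points of its orbit, the bids being determined by one real
number $p (x)$, and each point goes to the strictly highest bidder, if
there is one. The advantage is that local solutions $p$ can be combined
by taking their minimum.

The next two lemmas produce the local solutions.
Fix a finite set $D = \{ d_0, \dots, d_{m - 1} \} \subset \Gm$ with $m$
elements, such that $1 \in D = D^{-1}$, and fix subsets
$A, B \subset \Gm$.
The following notion is a variant of the Hall graphs used in distributed
computing~\cite{BMNSU}.

\begin{dfn}\label{SSDfn}
For a finite set $W \subset A$, set $B_W = B \SM D (A \SM W)$.
We call $W$ \emph{self-sufficient} if $|D S \cap B_W| > |S|$ for every
nonempty set $S \subset W$.
\end{dfn}

\begin{lem}\label{SSCover}
Suppose $\Gm$ is supramenable, and there is $\ld > 1$ such that
$|D S \cap B| \geq \ld |S|$ for all finite sets $S \subset A$.
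Then every element of $A$ is in a self-sufficient set.
\end{lem}

\begin{proof}
We start with an observation.
Suppose $W_1 \subset W \subset A$ are finite, $W_1$ is self-sufficient,
and $|D S \cap B_W| > |S|$ for every nonempty $S \subset W \SM W_1$.
Then $W$ is self-sufficient.
Indeed, for $S \subset W$, the sets $D (S \cap W_1) \cap B_{W_1}$ and
$D (S \SM W_1) \cap B_W$ are disjoint subsets of $D S \cap B_W$.
In particular, finite unions of self-sufficient sets are
self-sufficient.

Let $Z$ be the set of elements of $A$ which are in no self-sufficient
set, and suppose $Z \neq \varnothing$. For finite $S \subset Z$ define
\[
P (S) = (D S \cap B) \SM D (Z \SM S).
\]
Choose $\ep > 0$ with $m \ep < \ld - 1$.
Definition~\ref{SADfn} gives a nonempty finite set $S_0 \subset Z$ such
that $S_1 = (D^2 S_0 \cap Z) \SM S_0$ has at most $\ep |S_0|$ elements.
Since $D S_0 \cap D (Z \SM S_0) \subset D S_1$, we get
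$|P (S_0)| \geq (\ld - m \ep) |S_0| > |S_0|$.

Let $W_0$ be a minimal subset of $S_0$ with $|P (W_0)| > |W_0|$.
It is not empty.
If $S \subset W_0$ is nonempty, then
$P (W_0) \SM D S \subset P (W_0 \SM S)$, so minimality gives
\[
|D S \cap P (W_0)| \geq |P (W_0)| - |P (W_0 \SM S)|
   > |W_0| - |W_0 \SM S| = |S|.
\]
The finite set $(D^2 W_0 \cap A) \SM Z$ is contained in a
self-sufficient set $W_1$. Set $W = W_0 \cup W_1$.
If $\af \in A$ and $D \af$ meets $P (W_0)$, then $\af \in D^2 W_0$ and
$\af \not\in Z \SM W_0$, so $\af \in W$. Thus $P (W_0) \subset B_W$.
The observation now shows that $W$ is self-sufficient.
This contradicts $\varnothing \neq W_0 \subset Z$.
\end{proof}

We next define the bids.
For $0 \leq i \leq m - 1$ and $n \in \Z$, let $\bt_i (n)$ be the largest
integer which is at most $n$ and is congruent to $i$ modulo $m$.
Extend $\bt_i$ to $\R$ by linear interpolation.
These functions are continuous and nondecreasing, and:
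\begin{itemize}
\item[(B1)]
$t - m < \bt_i (t) \leq t$ and $\bt_i (t + m) = \bt_i (t) + m$ for
$t \in \R$.
\item[(B2)]
$\bt_i (n) \neq \bt_j (n')$ whenever $i \neq j$ and $n, n' \in \Z$.
\item[(B3)]
For $n \in \Z$, all but one of the $\bt_i$ are constant on
$[n - 1, \, n]$.
\end{itemize}

\begin{dfn}\label{WinDfn}
Let $W \subset A$ be finite and let $q \colon W \to \R$.
We say that $\af \in W$ \emph{wins} the element $\eta = d_i \af$ if
$\eta \in B_W$ and
\[
\bt_i ( q (\af) ) > \bt_j ( q (d_j^{-1} \eta) )
\]
for all $j \neq i$ such that $d_j^{-1} \eta \in W$.
We call $q$ \emph{good} if every $\af \in W$ wins at least one element.
\end{dfn}

The first half of the next proof is an ascending auction of a classical
type~\cite{DGS}. The second half supplies the continuity we need.

\begin{lem}\label{Path}
Let $W$ be self-sufficient.
Then there is a continuous path $(q_t)_{t \in [0, 1]}$ of good functions
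on $W$ with $q_0 \geq 1$ and $q_1 \leq 0$.
\end{lem}

\begin{proof}
If $q$ is integer valued, then by~(B2) every element of $D W \cap B_W$
has exactly one winner.
Using~(B1) and self-sufficiency, we get:
\begin{itemize}
\item[($*$)]
Suppose $q$ is integer valued, $S \subset W$ is nonempty, and
$q (\af) \geq q (\af') + m$ for all $\af \in S$ and $\af' \in W \SM S$.
Then the winners of the elements of $D S \cap B_W$ are in $S$ and depend
only on $q |_S$. So some $\af \in S$ wins at least two of these
elements.
\end{itemize}

We first find one good function. Start with $q = 0$.
As long as some $\af$ wins nothing, increase $q (\af)$ by $1$ for one
such $\af$.
By~(B3), just after this step $\af$ wins at most one element, and no
other member of $W$ has gained anything.
So a member whose value has ever been increased wins at most one element
at all later times.
If the process did not stop, then eventually ($*$) would apply to the
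set $S$ of members whose values are increased infinitely often, a
contradiction. So it stops at a good integer valued function.
By~(B1) we may add a multiple of $m$, obtaining a good integer valued
function $q_0 \geq 1$.

Now start with $q = q_0$, and visit the members of $W$ in a fixed cyclic
order, indefinitely. On visiting $\af$, decrease $q (\af)$ continuously
by $1$ if $\af$ wins at least two elements, and otherwise do nothing.
During such a move the other members keep what they have won, and
by~(B3) there is only one element which $\af$ can lose.
So $q$ is good at all times.
Let $S$ be the set of members whose values are decreased only finitely
often, and suppose $S \neq \varnothing$.
From some time on, $q |_S$ does not change and ($*$) applies to $S$ at
the start of every visit.
So a fixed member of $S$ wins two elements whenever it is visited, and
its value is decreased again. This is a contradiction.
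Hence all values tend to $- \infty$, and after finitely many moves we
reach a function $q_1 \leq 0$.
\end{proof}

\begin{thm}\label{CompSA}
Every action of a countable supramenable group on a compact metric space
has dynamical comparison.
\end{thm}

\begin{proof}
Let $K$ be compact and $V$ be open, with $\mu (K) < \mu (V)$ for all
$\mu \in M$. We may assume $K \neq \varnothing$.
Take $K'$ and $F$ from Lemma~\ref{Average}.
Set $\ld = 1 + 1 / |F|$ and
$D = F F^{-1} = \{ d_0, \dots, d_{m - 1} \}$. For $x \in X$ set
\[
A (x) = \{ \gm \in \Gm \colon \gm x \in K' \} \andeqn
B (x) = \{ \gm \in \Gm \colon \gm x \in V \}.
\]
For all $\gm \in \Gm$ we have
$|F \gm \cap A (x)| < |F \gm \cap B (x)| \leq |F|$, and therefore
$\ld |F \gm \cap A (x)| \leq |F \gm \cap B (x)|$.
Each element of $\Gm$ is in $F \gm$ for exactly $|F|$ values of $\gm$.
So for finite $S \subset A (x)$,
\[
\ld |F| \, |S| = \ld \sum_{\gm \in F^{-1} S} |F \gm \cap S|
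  \leq \sum_{\gm \in F^{-1} S} |F \gm \cap B (x)|
  \leq |F| \, |D S \cap B (x)|.
\]
Thus Lemma~\ref{SSCover} applies to $A (x)$ and $B (x)$.

For $x \in K$ we have $1 \in A (x)$.
Choose a self-sufficient set $W_x \subset A (x)$ containing $1$, and a
path $(q_{x, t})_{t \in [0, 1]}$ as in Lemma~\ref{Path}.
Let $P_x$ be the finite set $D W_x \cap B (x)_{W_x}$, and define
\[
O_x = \big\{ y \in X \colon {\mbox{$\eta y \in V$ for all $\eta \in P_x$,
 and $\af y \not\in K'$ for all $\af \in D P_x \SM W_x$}} \big\}.
\]
This set is open, and it contains $x$ by the definition of
$B (x)_{W_x}$.
Choose a continuous function $g_x \colon X \to [0, 1]$ which vanishes
off $O_x$ and is $1$ near $x$.
There is a finite set $K_0 \subset K$ such that the sets
$\{ g_x = 1 \}$, for $x \in K_0$, cover $K$.

Choose $R > 0$ such that $q_{x, t} \geq m - R$ for all $x \in K_0$ and
$t \in [0, 1]$.
Choose a continuous function $\rho \colon X \to \R$ which is $1$ on $K$
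and $- R$ off $K'$. Define a continuous function $p \colon X \to \R$ by
\[
p (z) = \min \Big( \rho (z), \,\,
   \min_{x \in K_0} \, \min_{\af \in W_x} \,
        q_{x, \, g_x (\af^{-1} z)} (\af) \Big).
\]
For $0 \leq i \leq m - 1$ set
\[
V_i = \big\{ y \in V \colon
   {\mbox{$\bt_i ( p (d_i^{-1} y) ) > \bt_j ( p (d_j^{-1} y) )$
      for all $j \neq i$}} \big\}.
\]
These are disjoint open subsets of $V$.
We finish the proof by showing that the sets $d_i^{-1} V_i$ cover $K$.

Let $z \in K$.
Taking $\af = 1$ and $x \in K_0$ with $g_x (z) = 1$, we see that
$p (z) \leq 0 < \rho (z)$.
So the minimum defining $p (z)$ is attained at some pair $(x, \af)$,
which we now fix.
Set $y = \af^{-1} z$ and $q = q_{x, \, g_x (y)}$.
Then $q (\af) = p (z) \leq 0$.
Since $q_{x, 0} \geq 1$, we have $g_x (y) \neq 0$, whence $y \in O_x$.
Because $q$ is good, $\af$ wins some $\eta = d_i \af \in P_x$.
Then $d_i z = \eta y \in V$.

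Let $j \neq i$ and set $\af' = d_j^{-1} \eta$, so that
$d_j^{-1} d_i z = \af' y$.
If $\af' \in W_x$, then the definition of $p$ gives
$p (\af' y) \leq q (\af')$, so
\[
\bt_j ( p (\af' y) ) \leq \bt_j ( q (\af') ) < \bt_i ( q (\af) )
   = \bt_i ( p (z) ).
\]
If $\af' \not\in W_x$, then $\af' y \not\in K'$ because $y \in O_x$.
So by~(B1),
\[
\bt_j ( p (\af' y) ) \leq - R \leq q (\af) - m < \bt_i ( q (\af) )
   = \bt_i ( p (z) ).
\]
Thus $d_i z \in V_i$, as desired.
\end{proof}

\begin{thm}\label{MainSA}
Let $\Gm$ be a countable supramenable group, for example a countable
group of locally subexponential growth.
Let $\Gm$ act minimally and topologically freely on a compact metric
space $X$.
Then $C^* (\Gm, X)$ has stable rank one and cancellation of projections.
\end{thm}

\begin{proof}
The group is amenable (take $Z = \Gm$ in Definition~\ref{SADfn}).
So the result follows from Theorems \ref{CompSA} and~\ref{tsr1}.
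\end{proof}

\section{An example and open problems}\label{Sec:Ex}

We finish by showing that stable rank one is the only part of
Theorem~6.11 of~\cite{Ph} which extends to all topologically free
minimal Cantor actions of amenable groups.
The obstruction is Villadsen's Chern class argument~\cite{Vl}, which
Giol and Kerr~\cite{GK} adapted to minimal homeomorphisms of infinite
dimensional spaces.
Here the high dimensional spaces come from the isotropy groups.
As in~\cite{Js}, some fixed point sets are nowhere dense but have
positive measure.

\begin{exa}\label{Ex}
There are a countable group $\Gm$, all of whose finitely generated
subgroups are virtually abelian, and a minimal topologically free action
of $\Gm$ on the Cantor set $X$, such that $A = C^* (\Gm, X)$ has the
following properties:
\begin{itemize}
\item[(1)]
$A$ has stable rank one.
\item[(2)]
There are projections $p \in A$ and $e \in M_2 (A)$ with
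$\tau (p) \leq \frac{1}{2}$ and $\tau (e) = 1$ for every tracial state
$\tau$ on $A$, such that $p$ is not Murray-von Neumann equivalent to a
subprojection of $e$. (Traces are extended to matrices by summing over
the diagonal.)
\item[(3)]
$A$ does not have real rank zero.
\item[(4)]
$A$ is not ${\mathcal{Z}}$-stable.
\end{itemize}

For a finite set $Y$ and an abelian group $L$, let $\Mon (Y, L)$ be the
group of $Y \times Y$ matrices over $C^* (L)$ which have exactly one
nonzero entry in each row and column, that entry being in $L$.
It contains $L^Y$ with finite index, and acts transitively on $Y$
through the underlying permutations.

We construct inductively finite sets $I_n \subset X_n$, finitely
generated virtually abelian groups
$\Gm_0 \subset \Gm_1 \subset \cdots$, and surjective homomorphisms
\[
\pi_n \colon \Gm_n \to \Mon (X_n, L_n),
\qquad {\mbox{where $L_n = (\Z^2)^{I_n}$.}}
\]
The group $\Gm_n$ acts on $X_n$ through $\pi_n$.
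As each $\Gm_n$ is constructed, we fix an enumeration of
$\Gm_n \SM \{ 1 \}$.
Let $I_0 = X_0$ be a point, let $\Gm_0 = \Z^2$, and let $\pi_0$ be the
identity map.

Suppose stage $n$ is complete.
Since $\Gm_n$ is residually finite, it has a normal subgroup $N_n$ of
finite index which omits the first $n$ elements of $\Gm_l \SM \{ 1 \}$
for each $l \leq n$.
Choose a nonempty finite set $J_n$, and set
$Y_n = J_n \amalg (\Gm_n / N_n)$.
We take the $J_n$ so large that
\[
c = \prod_{n = 0}^{\infty} \frac{|J_n|}{|Y_n|} > \frac{2}{3}.
\]
Let $\Gm_n$ act trivially on $J_n$ and by translation on $\Gm_n / N_n$.
Set $X_{n + 1} = X_n \times Y_n$ and $I_{n + 1} = I_n \times J_n$, so
that $L_{n + 1} = (L_n)^{J_n}$.
Define a homomorphism
$\psi_n \colon \Gm_n \to \Mon (X_{n + 1}, L_{n + 1})$ by taking
$\psi_n (\gm)$ to be the following block diagonal matrix.
On $X_n \times \{ j \}$, for $j \in J_n$, it is $\pi_n (\gm)$, with the
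entries placed in the $j$-th copy of $L_n$.
On $X_n \times (\Gm_n / N_n)$, it is the permutation matrix of $\gm$ for
the diagonal action.
Finally, set
\[
\Gm_{n + 1} = \Gm_n \times \Mon (X_{n + 1}, L_{n + 1}),
\]
let $\pi_{n + 1}$ be the second projection, and embed $\Gm_n$ in
$\Gm_{n + 1}$ by $\gm \mapsto (\gm, \psi_n (\gm))$.

The resulting action of $\Gm_n$ on $X_{n + 1} = X_n \times Y_n$ is the
diagonal one. So $\Gm = \bigcup_n \Gm_n$ acts on the Cantor set
$X = \varprojlim X_n = \prod_n Y_n$.
Since $\Gm_n$ is transitive on $X_n$, the action is minimal, and the
only invariant probability measure is the product of the uniform
measures.
Every $\gm \neq 1$ is in $\Gm_n \SM N_n$ for large $n$, and then moves
every point of $\Gm_n / N_n$.
So the points of $\prod_n (\Gm_n / N_n) \subset X$ have trivial
isotropy. Their orbits are dense, so the action is topologically free.
Now~(1) follows from Theorem~\ref{MainSA}.

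The algebras $A_n = C^* (\Gm_n, X_n)$ form an increasing sequence of
unital subalgebras of $A$ with dense union, and $A_0 = C (\T^2)$.
Sending $C (X_n)$ to the diagonal scalar matrices and $u_{\gm}$ to
$\pi_n (\gm)$ defines a unital homomorphism
\[
\sigma_n \colon A_n \to M_{|X_n|} ( C^* (L_n) )
    = C \big( (\T^2)^{I_n}, \, M_{|X_n|} \big).
\]
By induction, for $\gm \in \Gm_0$ the matrix $\pi_n (\gm)$ is the direct
sum of a permutation matrix on $X_n \SM I_n$ and the diagonal matrix on
$I_n$ whose $i$-th entry is $\gm$ in the $i$-th copy of $\Z^2$.
So there is a unital representation $\rho_n$ of $C (\T^2)$, of dimension
$|X_n| - |I_n|$, such that
\begin{equation}\label{Diag}
\sigma_n (b) (z) = {\mathrm{diag}} \big( b (z_i) \big)_{i \in I_n}
     \oplus \rho_n (b)
\end{equation}
for $b \in C (\T^2)$ and $z \in (\T^2)^{I_n}$.
Note that $|I_n| / |X_n|$ decreases to $c$.

We prove~(2).
Let $e \in M_2 (C (\T^2))$ be a rank one projection whose line bundle
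has first Chern class $\omega$ generating $H^2 (\T^2; \Z)$.
The diagonal entries of $e$ add up to $1$, so $\tau (e) = 1$ for every
tracial state $\tau$.
Let $p \in C (X_1)$ be the characteristic function of a set containing
between one third and one half of the points of $X_1$.
Tracial states restrict to invariant measures on $X$, so
$\tau (p) \leq \frac{1}{2}$.
Suppose $p$ is equivalent to a subprojection of $e$.
By the usual perturbation argument, this is already true in $M_2 (A_n)$
for some $n \geq 1$.
By~(\ref{Diag}), the vector bundle ${\mathcal{E}}$ defined by
$\sigma_n (e)$ has rank $|X_n|$ and total Chern class
$\prod_{i \in I_n} (1 + \omega_i)$, where $\omega_i$ is the pullback of
$\omega$ from the $i$-th factor.
Its Chern class of index $|I_n|$ is $\prod_i \omega_i$, which is nonzero
by the K\"{u}nneth formula.
On the other hand, $\sigma_n (p)$ is a constant projection of rank at
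least $\frac{1}{3} |X_n|$.
So ${\mathcal{E}}$ is the direct sum of a trivial bundle and a bundle of
rank at most $\frac{2}{3} |X_n| < |I_n|$.
This forces the same Chern class to vanish, a contradiction.

We prove~(3).
For $\zeta \in \T^2$ and $b \in A_n$, let $\tau_{n, \zeta} (b)$ be the
normalized trace of the matrix $\sigma_n (b) (\zeta, \dots, \zeta)$.
Fix a free ultrafilter on the nonnegative integers.
The limit of $\tau_{n, \zeta}$ along it is defined on $\bigcup_n A_n$,
and extends to a tracial state $\tau_{\zeta}$ on $A$.
If $b \in A_n$ is a projection, then $\tau_{n, \zeta} (b)$ does not
depend on $\zeta$, because $\T^2$ is connected.
Every projection in $A$ is equivalent to one in some $A_n$, so the
$\tau_{\zeta}$ all agree on projections.
But~(\ref{Diag}) gives
\[
\tau_{\zeta} (b) - \tau_{\zeta'} (b)
   = c \big( b (\zeta) - b (\zeta') \big)
\]
for $b \in C (\T^2)$, so they are distinct.
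Hence the projections do not span a dense subspace of $A$, which
implies~(3).

Finally, in a simple unital exact ${\mathcal{Z}}$-stable C*-algebra with
a trace, strict inequality on all tracial states implies subequivalence
of projections (Section~4 of~\cite{Rr2}). So~(4) follows from~(2).
\end{exa}

By Theorem~\ref{tsr1}, a positive answer to the following question would
give stable rank one for all topologically free minimal actions of
countable amenable groups on compact metric spaces.

\begin{qst}
Does every minimal action of a countable amenable group on a compact
metric space have comparison for small sets?
\end{qst}

In Section~\ref{Sec:SA}, only Lemma~\ref{SSCover} uses more than
amenability. In a general amenable group, the set $Z$ in its proof need
not contain F{\o}lner sets of its own.

The group in Example~\ref{Ex} was built for the purpose, and it would be
interesting to know how common this behavior is.

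\begin{qst}
Which countably infinite amenable groups have a topologically free
minimal action on the Cantor set whose crossed product is not
${\mathcal{Z}}$-stable? Is there a finitely generated solvable one?
\end{qst}

\begin{thebibliography}{99}

\bibitem{AL} M.~Alboiu and J.~Lutley,
\emph{The stable rank of diagonal ASH algebras and crossed products by
minimal homeomorphisms}, M\"{u}nster J. Math. \textbf{15} (2022).

\bibitem{AS} R.~J. Archbold and J.~S. Spielberg,
\emph{Topologically free actions and ideals in discrete C*-dynamical
systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994), 119--124.

\bibitem{BGK} J.~Bell, S.~Geffen, and D.~Kerr,
\emph{Stable rank one in nonnuclear crossed products}, arXiv:2511.20132.

\bibitem{Bl} B.~Blackadar, \emph{K-Theory for Operator Algebras},
2nd ed., Cambridge University Press, 1998.

\bibitem{BMNSU} S.~Brandt, Y.~Maus, A.~Narayanan, F.~Schager, and
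J.~Uitto, \emph{On the locality of Hall's theorem},
Proc. ACM-SIAM Symposium on Discrete Algorithms, 2025.

\bibitem{DGS} G.~Demange, D.~Gale, and M.~Sotomayor,
\emph{Multi-item auctions}, J. Political Economy \textbf{94} (1986),
863--872.

\bibitem{DZ} T.~Downarowicz and G.~Zhang,
\emph{Symbolic extensions of amenable group actions and the comparison
property}, Mem. Amer. Math. Soc. \textbf{281} (2023).

\bibitem{En} R.~Engelking, \emph{Dimension Theory}, North-Holland, 1978.

\bibitem{GGGKN} E.~Gardella, S.~Geffen, R.~Gesing, G.~Kopsacheilis, and
P.~Naryshkin, \emph{Essential freeness, allostery and
${\mathcal{Z}}$-stability of crossed products}, preprint, 2024.

\bibitem{GK} J.~Giol and D.~Kerr, \emph{Subshifts and perforation},
J. reine angew. Math. \textbf{639} (2010), 107--119.

\bibitem{GL} E.~Glasner and C.~Liu,
\emph{Comparison and almost finiteness for actions of amenable groups},
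arXiv:2609.23702.

\bibitem{HW} I.~Hirshberg and J.~Wu,
\emph{Long thin covers and nuclear dimension}, preprint, 2023.

\bibitem{Js} M.~Joseph,
\emph{Amenable wreath products with non almost finite actions of mean
dimension zero}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem{Kr} D.~Kerr, \emph{Dimension, comparison, and almost
finiteness}, J. Eur. Math. Soc. \textbf{22} (2020), 3697--3745.

\bibitem{KS} D.~Kerr and G.~Szab\'{o},
\emph{Almost finiteness and the small boundary property},
Comm. Math. Phys. \textbf{374} (2020), 1--31.

\bibitem{LN} C.~G. Li and Z.~Niu,
\emph{Stable rank of $C (X) \rtimes \Gamma$}, preprint, 2020.

\bibitem{LMW} C.~Liu, X.~Ma, and J.~Wu,
\emph{Groupoid strict comparison for ample groupoids: fiberwise
supramenability and topological amenability}, arXiv:2610.08511.

\bibitem{Nr1} P.~Naryshkin,
\emph{Polynomial growth, comparison, and the small boundary property},
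Adv. Math. \textbf{406} (2022).

\bibitem{Nr2} P.~Naryshkin,
\emph{URP, comparison, mean dimension, and sharp shift embeddability},
preprint, 2024.

\bibitem{Pt} G.~Petridis,
\emph{New proofs of Pl\"{u}nnecke-type estimates for product sets in
groups}, Combinatorica \textbf{32} (2012), 721--733.

\bibitem{Ph} N.~C. Phillips,
\emph{Crossed products of the Cantor set by free minimal actions of
$\Z^d$}, Comm. Math. Phys. \textbf{256} (2005), 1--42.
Numbering follows arXiv:math/0208085.

\bibitem{Rf} M.~A. Rieffel,
\emph{Dimension and stable rank in the K-theory of C*-algebras},
Proc. London Math. Soc. \textbf{46} (1983), 301--333.

\bibitem{Rr1} M.~R{\o}rdam,
\emph{On the structure of simple C*-algebras tensored with a
UHF-algebra}, J. Funct. Anal. \textbf{100} (1991), 1--17.

\bibitem{Rr2} M.~R{\o}rdam,
\emph{The stable and the real rank of ${\mathcal{Z}}$-absorbing
C*-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

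\bibitem{Rs} J.~M. Rosenblatt,
\emph{Invariant measures and growth conditions},
Trans. Amer. Math. Soc. \textbf{193} (1974), 33--53.

\bibitem{Sz} Y.~Suzuki,
\emph{Almost finiteness for general \'{e}tale groupoids and its
applications to stable rank of crossed products},
Int. Math. Res. Not. (2020).

\bibitem{Vl} J.~Villadsen, \emph{Simple C*-algebras with perforation},
J. Funct. Anal. \textbf{154} (1998), 110--116.

\end{thebibliography}

\end{document}
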